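\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hypothesis}{Hypothesis (U)}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Tr}{Tr}

\title[Decaying exponent bounds on extensions]{Decaying exponent bounds on the number of primitive extensions of number fields}
\author{Claude}
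\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a transitive permutation group of degree $n$, and put $\theta=\frac1n\log|G|$. We prove that a number field has $O(X^{C(\sqrt\theta+\theta)})$ $G$-extensions of discriminant at most $X$, with $C$ absolute. For almost simple groups of Lie type, of any rank, and for all primitive groups other than $A_n$ and $S_n$, we obtain the exponent $O(\log n/\sqrt n)$. The previous exponents, due to Lemke Oliver, could be as large as a multiple of $\log n$. For $A_n$ and $S_n$ we use the recently announced uniform Bombieri--Lang theorem. Granting it, we show that there are $O_{n,\epsilon}(X^{1+\epsilon})$ fields of degree $n$ and discriminant at most $X$, which is the uniform exponent conjecture with the optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field of degree $d$. For $n\ge2$ and $X\ge1$, write
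\[
\F_{n,k}(X):=\{K\subseteq\overline\Q : k\subseteq K,\ [K:k]=n,\ |\Disc(K)|\le X\},
\]
where $\Disc(K)$ is the absolute discriminant. This set is expected to grow linearly in $X$. After work of Schmidt \cite{Schmidt}, Ellenberg and Venkatesh \cite{EV}, and Couveignes \cite{Couveignes}, Lemke Oliver and Thorne \cite{LOT} bounded it for $k=\Q$ by $O_n(X^{c(\log n)^2})$. The \emph{uniform exponent conjecture}, as it is named in \cite{LO}, asks for an exponent that does not depend on $n$.

For a transitive group $G\le S_n$, let $\F_{n,k}(X;G)$ consist of the $G$-extensions in $\F_{n,k}(X)$, that is, those whose normal closure over $k$ has Galois group permutation isomorphic to $G$. Lemke Oliver \cite[Theorem 1.1]{LO} proved that $\#\F_{n,k}(X;G)\ll_{n,d}X^{Cm}$ when $G$ is almost simple of Lie type and rank $m$, which settles the conjecture for such groups in bounded rank. Our first theorem removes the restriction on the rank, and gives an exponent that tends to zero. Here and below, $C$ denotes an absolute constant, and all bounds hold for every $k$ and every $X\geq 1$.

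\begin{theorem}\label{thm:lie}
Let $G$ be an almost simple group of Lie type and rank $m$, acting faithfully and transitively in degree $n$. Then
\[
\#\F_{n,k}(X;G)\ll_{n,d}X^{C\sqrt{m\log n/n}},
\]
and this exponent is $O(\log n/\sqrt n)$. More precisely, one may take the exponent $C\sqrt{n_0\log|G|}/n$, where $n_0$ is the least degree of a faithful transitive action of $G$.
\end{theorem}

For primitive groups other than $A_n$ and $S_n$, the exponent obtained in \cite[Theorem 1.2]{LO} is $C\log n$. We save a factor $\sqrt n$.

\begin{theorem}\label{thm:primitive}
If $G$ is primitive of degree $n$ and $G\ne A_n,S_n$, then
\[
\#\F_{n,k}(X;G)\ll_{n,d}X^{C\log n/\sqrt n}.
\]
Apart from the factor $C\log n$, this is best possible: for infinitely many $n$ there is such a group with $\#\F_{n,\Q}(X;G)\gg_n X^{1/(6\sqrt n)}$ for all large $X$.
\end{theorem}

Our last example concerns Galois extensions. Here Lemke Oliver \cite{LO-Galois} obtained the exponent $4|G|^{-1/2}$, and observed that no exponent $O(|G|^{-1/2-\delta})$ was known, even for the groups $\mathbb F_p\rtimes\mathbb F_p^\times$.

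\begin{theorem}\label{thm:galois}
For any finite group $G\neq1$ in its regular representation,
\[
\#\F_{|G|,k}(X;G)\ll_{|G|,d}X^{C|G|^{-2/3}\sqrt{\log|G|}}.
\]
\end{theorem}

All three theorems come from one general bound, which depends only on the order and degree of the group.

\begin{theorem}\label{thm:general}
Let $G$ be any transitive group of degree $n\ge2$, and put $\theta=\frac1n\log|G|$. Then
\[
\#\F_{n,k}(X;G)\ll_{n,d}X^{C(\sqrt\theta+\theta)}.
\]
\end{theorem}

In particular, the hypothesis on classical composition factors in \cite[Corollary 1.7]{LO} is unnecessary.

\begin{corollary}\label{cor:factors}
Let $a\ge4$, and let $G$ be a transitive group of degree $n$ with no alternating composition factor of degree greater than $a$. Then $\#\F_{n,k}(X;G)\ll_{n,d}X^{C\log a}$.
\end{corollary}

For $A_n$ and $S_n$ themselves this gives the exponent $O(\log n)$, which is unbounded. To treat them we use a further input. Alp\"oge et al.\ \cite{UBL} have recently announced a proof of the uniform Bombieri--Lang conjecture, and Ben-Porath \cite[Proposition 3.6]{BP} has deduced from it a statement about fibrations, which we record in Section \ref{sec:lang} as Hypothesis (U). According to \cite{BP}, the proof in \cite{UBL} is so far available only as a Lean formalization. We have not checked it, so we keep (U) as an explicit assumption. No other result of this paper depends on it.

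\begin{theorem}\label{thm:linear}
Assume Hypothesis \textup{(U)}. Then for every $n\ge2$ and $\epsilon>0$,
\[
\#\F_{n,k}(X)\ll_{n,d,\epsilon}X^{1+\epsilon}.
\]
If $G$ contains no transposition, for example if $G=A_n$, then $\#\F_{n,k}(X;G)\ll_{n,d,\epsilon}X^{1/2+\epsilon}$.
\end{theorem}

Granting \cite{UBL}, this proves the uniform exponent conjecture in full. The exponent $1$ cannot be lowered, as the quadratic extensions of a fixed field show, and the exponents for $S_n$ and $A_n$ are those predicted by Malle \cite{Malle}. For groups of Lie type Malle predicts an exponent of order $1/n$, which we do not reach with or without (U). Also, unlike many of those in \cite{LO}, our implied constants are not explicit.

We now describe the proof of Theorem \ref{thm:general}. The bounds in \cite{EV,LOT,LO} recover a field from the values of invariant polynomials at a tuple of its integers, so their exponents are governed by the degrees of these invariants. We also work with tuples of integers, but construct no invariants. We fix the discriminant and the local behavior at the ramified primes, and reduce the small integers of all the fields modulo a large prime $q$. The residues coming from distinct fields overlap very little. If there are too many fields, a random affine subspace modulo $q$ therefore captures a set of points that lies on no hypersurface of low degree. The determinant method of Bombieri and Pila \cite{BombieriPila} and Heath-Brown \cite{HB} shows that it does lie on one. The Galois group enters only through the number of conjugates of certain $p$-adic regions. Its cost is the square root of the logarithm of that number, as in the counting step of Roth's theorem.

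Chow and Dietmann \cite{CD} have used the determinant method, on surfaces, to count fields of small degree. The use of congruences at ramified primes and the passage between permutation representations both appear in \cite{Bhargava,LO}, and the latter already in \cite{EV}. The proof of Theorem \ref{thm:linear} follows Ben-Porath \cite{BP}, who counts polynomials by slicing a quotient variety into pieces of general type. The relation between counting fields and counting rational points on such quotients was studied in \cite{EV,Yasuda}.

\subsection{Organization}
Section \ref{sec:prelim} collects facts about permutation groups, discriminants, and lattices. Section \ref{sec:det} contains the main argument, which bounds the number of solutions to an embedding problem with given discriminant. Section \ref{sec:general} deduces Theorem \ref{thm:general}, and Section \ref{sec:lang} proves Theorem \ref{thm:linear}. The remaining results are proved in Section \ref{sec:proofs}. Constants implied by $O(\cdot)$ in an exponent are always absolute.

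\section{Preliminaries}\label{sec:prelim}

\subsection{Permutation groups}
For a permutation $g$ of a finite set $\Omega$, let $\supp(g)$ be the set of points it moves, let $\mu_\Omega(g)=|\supp(g)|/|\Omega|$, and let $\ind(g)$ be $|\Omega|$ minus the number of cycles of $g$. Then
\begin{equation}\label{eq:ind}
\ind(g)\le|\supp(g)|\le2\ind(g).
\end{equation}
We write $\ind(G)$ for the least index of a nontrivial element of $G$.

\begin{lemma}\label{lem:shearer}
Let $G$ be transitive on a set $\Omega$ of size $n\geq 2$, let $\Gamma\unlhd G$, and let $\Sigma\subseteq\Omega$. The group $\Gamma_\Sigma$ of elements of $\Gamma$ supported in $\Sigma$ has order at most $|\Gamma|^{|\Sigma|/n}$. In particular, $1/\ind(G)\le\frac3n\log|G|$.
\end{lemma}
\begin{proof}
Shearer's inequality \cite{CGFS} says that if a random set $S$ of coordinates contains each coordinate with probability $\alpha$, then the mean entropy of the restriction of a random vector to $S$ is at least $\alpha$ times its total entropy. Apply this to a uniformly random element of $\Gamma$, viewed as a function on $\Omega$, and a random $G$-translate $S$ of $\Omega\setminus\Sigma$. Since $\Gamma$ is normal, each restriction has entropy $\log[\Gamma:\Gamma_\Sigma]$, and $\alpha=1-|\Sigma|/n$. This gives the first claim. Taking $\Gamma=G$ and $\Sigma=\supp(g)$ with $g\neq1$ gives $\log2\le\frac2n\ind(g)\log|G|$.
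\end{proof}

\begin{definition}
A primitive group $P$ has \emph{type} $(a,l,s)$, where $1\le l\le a/2$, if $A_a^s\le P\le S_a\wr S_s$ and $P$ acts on the $s$-tuples of $l$-subsets of $\{1,\dots,a\}$. We call $P$ \emph{large} if it has such a type with $a\ge7$.
\end{definition}

A large group also acts faithfully and transitively on $as$ points, and we call this its \emph{small action}. Its unique minimal normal subgroup is $A_a^s$, which has trivial centralizer.

\begin{lemma}\label{lem:large}
Let $P$ be primitive on a set $\Omega$ of size $b\geq2$.
\begin{enumerate}[i)]
\item If $P$ has type $(a,l,s)$ and $\Omega'$ is the set of $as$ points, then $\mu_{\Omega'}(g)\le2\mu_\Omega(g)$ for all $g \in P$, and $\mu_\Omega(g)\ge1/a$ for $g\ne1$.
\item If $P$ is not large, then $\mu_\Omega(g)\ge1/6$ for all $g\ne1$, and $\log|P|\ll(\log b)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g$ permutes the $s$ coordinates nontrivially, then $\mu_\Omega(g)\ge1-1/\binom al\ge\frac12$. Otherwise $g=(g_1,\dots,g_s)$. Suppose that $g_i$ moves $\sigma$ points. For a random $l$-set $Y$ and a random $y\in Y$, we have $g_iy\notin Y$ with probability $\frac\sigma a\cdot\frac{a-l}{a-1}$. Hence $\mu_\Omega(g)\ge\sigma/2a$ for each $i$, and i) follows.

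Suppose that $P$ is not of any type $(a,l,s)$. Then every nontrivial element moves at least $b/3$ points \cite[Theorem 2]{LS}, and either $P$ is one of four Mathieu groups or $|P|<b^{1+\log_2b}$ \cite[Theorem 1.1]{Maroti}. If $P$ has a type with $a\le6$, use i) and the bounds $|P|\le720^ss!$ and $s\le\log_2b$.
\end{proof}

\subsection{Fields and discriminants}
Fix embeddings of $\overline\Q$ into $\mathbb C$ and into each $\overline\Q_p$, and let $G_\Q$ and $G_{\Q_p}$ be the absolute Galois groups. Homomorphisms from them are always continuous. To $\rho\colon G_\Q\to S_n$ with transitive image we attach
\[
\OO_\rho:=\{x\in\overline\Z^n:\gamma(x_i)=x_{\rho(\gamma)i}\text{ for all }\gamma\in G_\Q\text{ and all }i\}.
\]
The first coordinate identifies $\OO_\rho$ with the ring of integers of a field $K_\rho$ of degree $n$, and the $n$ coordinates are its embeddings. Each isomorphism class of fields of degree $n$ arises from at least one and at most $n!$ homomorphisms. The completion $\OO_\rho\otimes\Z_p$ is the subring of $\overline\Z_p^n$ defined by the same formula for $\gamma\in G_{\Q_p}$. It therefore depends only on $\rho|_{G_{\Q_p}}$, and a $\Z_p$-basis of it is a basis of $\overline\Q_p^n$.

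For each $p$, fix an element $\tau_p$ of the inertia group that topologically generates its tame quotient. We use the following standard facts.
\begin{itemize}
\item The number of homomorphisms $G_{\Q_p}\to S_n$ is $O_n(1)$, uniformly in $p$.
\item The valuation $v_p(\Disc K_\rho)$ is $O_n(1)$, and equals $\ind(\rho(\tau_p))$ if $p>n$.
\item The root discriminant $\rd(K)=|\Disc(K)|^{1/[K:\Q]}$ does not decrease in extensions.
\end{itemize}
We also use the divisor bound $c^{\omega(\Delta)}\ll_{c,\epsilon}\Delta^\epsilon$, where $\omega$ counts prime factors. The next lemma is a form of the ``representation swapping'' of \cite{LO}.

\begin{lemma}\label{lem:swap}
Let $P$ act faithfully and transitively on $\Omega$ and on $\Omega'$, and suppose that $\mu_{\Omega'}(g)\le c\,\mu_\Omega(g)$ for all $g\in P$, where $c\ge1$. Let $K/F$ and $K'/F$ be the extensions corresponding to $\Omega$ and $\Omega'$ inside a Galois $P$-extension of a number field $F$. Then $\rd(K')\ll\rd(K)^{2c}$, with a constant depending only on $|P|$ and $[F:\Q]$.
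\end{lemma}
\begin{proof}
The embeddings of $K$ and of $K'$ are fibered over those of $F$. If $\gamma\in G_\Q$ moves an embedding of $F$, then it moves everything above it. Otherwise it acts on the two fibers as a single element of $P$. So the proportion of embeddings moved by $\gamma$ is at most $c$ times as large for $K'$ as for $K$. Apply this to $\tau_p$ for $p>|P|[F:\Q]$, and use \eqref{eq:ind}. The remaining primes contribute a bounded factor.
\end{proof}

Since $K$ and $K'$ have the same normal closure over $F$, the same rational primes ramify in both, and each determines the other up to a bounded number of choices.

\subsection{Geometry of numbers}
For an algebraic integer $x$, or a tuple of them, let $\|x\|$ be the largest absolute value of a conjugate of an entry.

\begin{lemma}\label{lem:lattice}
Let $K$ be a field of degree $n$, put $\Delta=|\Disc(K)|$, and let $\ell$ be a prime.
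\begin{enumerate}[i)]
\item If $T/\Delta^{1/n}$ is large enough in terms of $n$ and $\ell$, then each class of $\OO_K/\ell\OO_K$ contains $\gg_{n,\ell}T^n\Delta^{-1/2}$ elements with $\|x\|\le T$.
\item A $\Q$-subspace of $K$ of dimension $j$ contains at most $(2T+1)^j$ elements of $\OO_K$ with $\|x\|\le T$.
\end{enumerate}
\end{lemma}
\begin{proof}
A reduced basis $v_1,\dots,v_n$ of $\OO_K$ satisfies $\prod\|v_i\|\ll_n\Delta^{1/2}$ by Minkowski's theorem, and $\|v_i\|\ll_n\Delta^{1/n}$ by \cite[Theorem 3.1]{BSTTTZ}. For i), take $\sum a_iv_i$ with $|a_i|\le T/(n\|v_i\|)$ and each $a_i$ in a prescribed class modulo $\ell$. For ii), note that distinct integers are at distance at least $1$, and compare volumes in the real span of the subspace.
\end{proof}

\begin{lemma}\label{lem:coset}
Let $\Lambda$ be the $\Z_\ell$-span of a basis of $\overline\Q_\ell^N$, and let $f$ be a nonzero polynomial over $\overline\Q_\ell$ of degree less than $\ell$. Then there is a coset of $\ell\Lambda$ in $\Lambda$ on which $f$ has no zero.
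\end{lemma}
\begin{proof}
Write $f$ in the coordinates given by the basis, and scale it so that its coefficients are integral and one is a unit. Its reduction is a nonzero polynomial of degree less than $\ell$, so it does not vanish on all of $\mathbb F_\ell^N$.
\end{proof}

\section{Bounds on number fields via the determinant method}\label{sec:det}

Let $G\le S_n$ be transitive, let $\Gamma\unlhd G$, and fix $\phi\colon G_\Q\to G/\Gamma$. For a positive integer $\Delta$, let $\mathcal L(\phi,\Delta)$ be the set of surjections $\rho\colon G_\Q\to G$ that lift $\phi$ and satisfy $|\Disc(K_\rho)|=\Delta$.

\begin{theorem}\label{thm:lifts}
Suppose that $\Gamma\ne1$, and put
\[
\theta=\frac{\log|\Gamma|}n,\qquad\kappa=\max_{1\ne g\in G}\frac{\log[\Gamma:C_\Gamma(g)]}{\ind(g)}.
\]
Let $r$ be the least multiple of $6$ exceeding $676\,\theta$, and let
\[
t=\min\{r/2,\sqrt{r\kappa}\}+13\sqrt{r\theta}.
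\]
Then $t<r$, and $\#\mathcal L(\phi,\Delta)\ll_{n,\epsilon}\Delta^{t+\epsilon}$ for every $\epsilon>0$.
\end{theorem}

\subsection{Auxiliary polynomials}
We first show that the mean of a linear form over the exponents of monomials changes little when the distribution is replaced by one of bounded density.

\begin{lemma}\label{lem:mean}
Let $N\ge1$ and $\delta>0$, let $D$ be sufficiently large in terms of them, and put $B=\binom{D+N}N$. Let $c\ge1$, and let $\beta$ be a random element of $\{\beta\in\Z_{\ge0}^N:|\beta|\le D\}$ that takes each value with probability at most $c/B$. Then for every $w\in\mathbb R_{\ge0}^N$,
\[
\mathbb E[w\cdot\beta]\ge\frac D{N+1}\Big((1-\delta)\|w\|_1-\|w\|_2\sqrt{2\log c}\Big).
\]
\end{lemma}
\begin{proof}
Let $\xi$ be uniform on the simplex $\{\xi\in\mathbb R_{\ge0}^N:\sum\xi_j\le N+1\}$, and let $R$ be an independent Gamma variable of shape $N+1$ and mean $1$. The coordinates of $R\xi$ are independent exponential variables of mean $1$. By Jensen's inequality in $R$, for $\lambda>0$,
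\[
\mathbb E\,e^{-\lambda w\cdot\xi}\le\mathbb E\,e^{-\lambda w\cdot R\xi}=\prod_j(1+\lambda w_j)^{-1}\le\exp\big(-\lambda\|w\|_1+\tfrac12\lambda^2\|w\|_2^2\big).
\]
Now put $\xi'=\frac{N+1}{D+N}(\beta+\upsilon)$, where $\upsilon$ is independent and uniform on $[0,1)^N$. This lies in the same simplex, and its density with respect to the law of $\xi$ is at most
\[
\frac cB\cdot\frac{(D+N)^N}{N!}\le ce^{N^2/D}=:c'.
\]
Thus $\exp(-\lambda\mathbb E[w\cdot\xi'])\le\mathbb E\,e^{-\lambda w\cdot\xi'}\le c'\,\mathbb E\,e^{-\lambda w\cdot\xi}$. Optimizing $\lambda$ gives
\[
\mathbb E[w\cdot\xi']\ge\|w\|_1-\|w\|_2\sqrt{2\log c'}\ge\big(1-N\sqrt{2/D}\big)\|w\|_1-\|w\|_2\sqrt{2\log c}.
\]
Finally, $\mathbb E[w\cdot\beta]\ge\frac D{N+1}\mathbb E[w\cdot\xi']-\frac12\|w\|_1$. So it suffices that $N\sqrt{2/D}+\frac{N+1}{2D}\le\delta$.
\end{proof}

A \emph{$p$-adic polydisc} of \emph{weight} $w$ is a set of the form
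\[
y+\pi_1\overline\Z_pu_1+\dots+\pi_N\overline\Z_pu_N,
\]
where $y,u_1,\dots,u_N\in\overline\Z_p^N$ and the $\pi_j\in\overline\Z_p$ satisfy $w_j=-\log|\pi_j|_p$. Here $|p|_p=1/p$.

\begin{proposition}\label{prop:det}
Given $N\ge1$ and $\delta>0$, there is an integer $D$ with the following property. Let $\mathcal S\subseteq\overline\Z^N$ be a set of points with $\|x\|\le T$. Suppose that for each $p$ in a finite set of primes and each $\gamma\in G_\Q$, the set $\gamma\mathcal S$ is covered by at most $c_p$ $p$-adic polydiscs of weight $w_p$. If
\begin{equation}\label{eq:gain}
\sum_p\Big((1-\delta)\|w_p\|_1-\|w_p\|_2\sqrt{2\log c_p}\Big)>N\log T+1,
\end{equation}
then some nonzero polynomial over $\overline\Q$ of degree at most $D$ vanishes on $\mathcal S$.
\end{proposition}
\begin{proof}
Take $D$ as in Lemma \ref{lem:mean}, and so large that $(N+1)\log B\le D$. If there is no such polynomial, then there are $x_1,\dots,x_B\in\mathcal S$ for which the algebraic integer
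\[
\Theta=\det(x_i^\alpha)_{i\le B,\,|\alpha|\le D}
\]
is nonzero. Since $\sum_\alpha|\alpha|=BDN/(N+1)$, each conjugate satisfies
\[
\log|\gamma\Theta|\le B\log B+\frac{BD}{N+1}N\log T\le\frac{BD}{N+1}(N\log T+1).
\]

Fix $p$ and $\gamma$, and assign each $\gamma x_i$ to one of the $c_p$ polydiscs containing it. For a point $x=y+\sum\pi_jz_ju_j$ of a polydisc, we may write
\[
(x^\alpha)_\alpha=\sum_{|\beta|\le D}\pi^\beta z^\beta\mathbf c_\beta,
\]
where $\mathbf c_\beta\in\overline\Z_p^B$ depends only on $\beta$ and the polydisc. Expand $\gamma\Theta$ by multilinearity in its rows. A term is indexed by $(\beta_1,\dots,\beta_B)$, and it vanishes if two rows use the same polydisc and the same $\beta$. In a nonzero term, each $\beta$ therefore occurs at most $c_p$ times. The term has absolute value at most $\exp(-\sum_iw_p\cdot\beta_i)$. Applying Lemma \ref{lem:mean} to $\beta_i$ with $i$ uniformly random, we get
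\[
-\log|\gamma\Theta|_p\ge\frac{BD}{N+1}\Big((1-\delta)\|w_p\|_1-\|w_p\|_2\sqrt{2\log c_p}\Big).
\]
By \eqref{eq:gain}, the norm $\nu$ of $\Theta$ satisfies $|\nu|\prod_p|\nu|_p<1$. This is impossible for a nonzero rational integer.
\end{proof}

Ramified primes supply polydiscs at no cost.

\begin{lemma}\label{lem:tame}
Let $p>n$ and $g\in S_n$. There is a polydisc in $\overline\Z_p^n$ that contains $\OO_\rho$ for every $\rho$ with $\rho(\tau_p)=g$. Its weights depend only on the cycle type of $g$, are less than $\log p$, and sum to $\frac12\ind(g)\log p$.
\end{lemma}
\begin{proof}
Let $x\in\OO_\rho$, and consider a cycle of $g$ of length $l$ through a point $i$. Since $p>n$, ramification is tame, so $x_i$ lies in $\Q_p^{\mathrm{ur}}(\varpi)$, where $\varpi^l=p$. Write $x_i=\sum_{j<l}a_j\varpi^j$ with $a_j$ integral and unramified, and put $\zeta=\tau_p(\varpi)/\varpi$. Then
\[
(x_{g^bi})_{0\le b<l}=(\tau_p^bx_i)_{0\le b<l}=\sum_{j<l}a_j\varpi^j(\zeta^{bj})_{0\le b<l}.
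\]
This cycle contributes the weights $\frac jl\log p$ for $0\le j<l$, whose sum is $\frac{l-1}2\log p$.
\end{proof}

\subsection{Congruences between distinct fields}

\begin{lemma}\label{lem:overlap}
Let $K$ and $K'$ be nonisomorphic fields of degree $n$, let $T\ge1$, and let $q>2nT^5$ be prime. Fix a ring isomorphism $\OO_K/q\simeq\OO_{K'}/q$. Consider the pairs $(x,x')\in\OO_K\times\OO_{K'}$ with $\|x\|,\|x'\|\le T$ whose reductions correspond. Their first entries span a subspace of $K$ of dimension at most $n/2$.
\end{lemma}
\begin{proof}
Let $W\subseteq K\times K'$ be the span of the pairs, and let $W^j$ be the span of the products of $j$ of them. Since $(1,1)\in W$, we have $W^j\subseteq W^{j+1}$. Put $\lambda(x,x')=\Tr x-\Tr x'$. Traces modulo $q$ depend only on the $\mathbb F_q$-algebra. So the value of $\lambda$ on a product of five pairs is a multiple of $q$ of size at most $2nT^5$, and hence is zero. Thus $W^2$ and $W^3$ are orthogonal under the nondegenerate form $(u,v)\mapsto\lambda(uv)$, and
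\[
\dim W^2+\dim W^3\le2n.
\]

Suppose that the projection $W_1\subseteq K$ of $W$ has dimension greater than $n/2$. Then $W_1$ is not totally isotropic for any of the nondegenerate forms $\Tr(axy)$ with $a\in K^\times$, so $W_1^2=K$. Hence $\dim W^2\ge n$. It follows that $W^2=W^3$, and that this space has dimension $n$. It is therefore a subring of $K\times K'$ that projects isomorphically onto $K$. The second projection then embeds $K$ in $K'$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lifts}}
The choice of $r$ gives $13\sqrt{r\theta}<r/2$, so $t<r$. We may assume that $t+\epsilon<r$ and that $\Delta$ is large in terms of $n$ and $\epsilon$. Put
\[
N=nr,\qquad s=N/6,\qquad T=\Delta^{3/n},\qquad\delta=\tfrac1{16}\sqrt{\theta/r}.
\]
Let $D$ be given by Proposition \ref{prop:det}, and let $\ell$ be the least prime exceeding $D$. Define $Q$ by $Q^s=\Delta^{5r/2+t}$, so that $Q=T^5\Delta^{t/s}$. At most $n$ primes larger than $Q$ divide $\Delta$, so there is a prime $q\nmid\Delta$ with $Q<q\ll_nQ$. Note that $q>2nT^5$.

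The restrictions of $\rho$ to the groups $G_{\Q_p}$ with $p\mid q\ell\Delta$ can be chosen in $O(\Delta^{\epsilon/2})$ ways. So it suffices to derive a contradiction from the existence of a set $\mathcal M\subseteq\mathcal L(\phi,\Delta)$ of size $M=\lceil\Delta^{t+\epsilon/2}\rceil$ on which these restrictions agree, and for which the fields $K_\rho$ are pairwise nonisomorphic. For $p\in\{q,\ell\}$, the lattice $\Lambda_p=(\OO_\rho\otimes\Z_p)^r\subseteq\overline\Z_p^N$ is then the same for all $\rho\in\mathcal M$.

\smallskip
\emph{Step 1: many residues modulo $q$.} For $u\in\Lambda_\ell/\ell\Lambda_\ell$ and $\rho\in\mathcal M$, let $R_{u,\rho}$ be the image in $\Lambda_q/q\Lambda_q\simeq\mathbb F_q^N$ of
\[
\{x\in\OO_\rho^r:\|x\|\le T,\ x\equiv u\bmod\ell\Lambda_\ell\}.
\]
Reduction is injective on this set because $q>2T$. Lemmas \ref{lem:lattice} and \ref{lem:overlap} give
\[
|R_{u,\rho}|\gg(T^n\Delta^{-1/2})^r=\Delta^{5r/2},\qquad|R_{u,\rho}\cap R_{u,\rho'}|\ll T^{nr/2}=\Delta^{3r/2}\quad(\rho\ne\rho').
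\]
Since $M=o(\Delta^r)$, inclusion--exclusion shows that $R_u=\bigcup_\rho R_{u,\rho}$ satisfies
\[
|R_u|\gg M\Delta^{5r/2}\gg q^s\Delta^{\epsilon/2}.
\]

\smallskip
\emph{Step 2: a random subspace.} Let $U\subseteq\mathbb F_q^N$ be a uniformly random affine subspace of codimension $s$. It contains a given point with probability $q^{-s}$, and two given distinct points with probability at most $q^{-2s}$. So $|U\cap R_u|$ has mean $q^{-s}|R_u|$, and its variance is at most its mean. By Chebyshev's inequality, $U$ misses $R_u$ with probability $O(\Delta^{-\epsilon/2})$. There are only $\ell^N=O_n(1)$ classes $u$, so some $U$ meets every $R_u$.

We obtain a set $\mathcal S\subseteq\bigcup_{\rho\in\mathcal M}\OO_\rho^r$ of points with $\|x\|\le T$ that reduces into $U$ modulo $q$ and meets every class of $\Lambda_\ell/\ell\Lambda_\ell$. By Lemma \ref{lem:coset}, no nonzero polynomial of degree at most $D$ vanishes on $\mathcal S$. We will contradict this by verifying \eqref{eq:gain}.

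\smallskip
\emph{Step 3: the prime $q$.} The preimage of $U$ in $\Lambda_q$ lies in a polydisc with $s$ weights equal to $\log q$ and the others zero. An element $\gamma\in G_\Q$ acts on $\OO_\rho^r$ by the permutation of coordinates $\rho(\gamma)$, which lies in the coset $\phi(\gamma)$ for every $\rho\in\mathcal M$. So we may take $c_q=|\Gamma|=e^{\theta n}$. The term for $q$ in \eqref{eq:gain} is
\[
s\log q\,\big(1-\delta-\sqrt{12\theta/r}\big)\ge\Big(\frac{5r}2+t-\frac{25}2\sqrt{r\theta}-\frac{7r\delta}2\Big)\log\Delta.
\]
Here we used $s\log q\ge(\frac{5r}2+t)\log\Delta$, $t<r$, and $\frac72\sqrt{12}<\frac{25}2$.

\smallskip
\emph{Step 4: the ramified primes.} Let $p>n$ divide $\Delta$. The element $g=\rho(\tau_p)$ is the same for all $\rho\in\mathcal M$, and $v:=v_p(\Delta)=\ind(g)$. We have $\gamma\OO_\rho=\OO_{\rho'}$, where $\rho'=\rho(\gamma)^{-1}\rho\,\rho(\gamma)$. As $\rho(\gamma)$ lies in a fixed coset of $\Gamma$, the element $\rho'(\tau_p)$ takes at most $[\Gamma:C_\Gamma(g)]$ values. By Lemma \ref{lem:tame}, we may therefore take
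\[
\log c_p\le\kappa v,\qquad\|w_p\|_1=\frac r2v\log p,\qquad\|w_p\|_2^2\le\frac r2v(\log p)^2.
\]
The term for $p$ in \eqref{eq:gain} is at least $\big((1-\delta)\frac r2-\sqrt{r\kappa}\big)v\log p$. We include these primes if $\sqrt{r\kappa}<r/2$, and omit them otherwise. The primes $p\le n$ contribute a bounded factor to $\Delta$, so in both cases the total is at least
\[
\Big(\frac r2-\min\{r/2,\sqrt{r\kappa}\}-\frac{r\delta}2\Big)\log\Delta-O_n(1).
\]

Adding the last two steps, the left side of \eqref{eq:gain} is at least
\[
\Big(3r+\frac12\sqrt{r\theta}-4r\delta\Big)\log\Delta-O_n(1)=N\log T+\frac14\sqrt{r\theta}\log\Delta-O_n(1).
\]
Thus \eqref{eq:gain} holds for large $\Delta$, and Proposition \ref{prop:det} contradicts Step 2. \qed

\section{Bounds on general extensions}\label{sec:general}

\subsection{A primitive step}
We next remove the parameter $\kappa$ when $\Gamma$ is the kernel of the action on a system of minimal blocks.

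\begin{proposition}\label{prop:step}
Let $G\le S_n$ be transitive, with a system of blocks of size at least $2$ such that the stabilizer of a block induces a primitive group $P$ on it. Let $\Gamma$ be the kernel of the action on blocks, and put $\theta=\frac1n\log|\Gamma|$. Then, uniformly in $\phi$,
\[
\#\mathcal L(\phi,\Delta)\ll_{n,\epsilon}\Delta^{O(\sqrt\theta+\theta)+\epsilon}.
\]
\end{proposition}
\begin{proof}
If $\Gamma=1$ there is at most one lift, so assume that $\Gamma\ne1$.

Suppose first that $P$ is not large. Let $1\ne g\in G$, and let $\Sigma$ be the union of the blocks that meet $\supp(g)$. By Lemma \ref{lem:large}, $g$ moves at least a sixth of the points of each such block, so $|\Sigma|\le12\ind(g)$. For $\sigma\in\Gamma$, the commutator $g^{-1}\sigma^{-1}g\sigma$ lies in $\Gamma$ and is supported in $\Sigma$. Hence $[\Gamma:C_\Gamma(g)]\le|\Gamma_\Sigma|$, and Lemma \ref{lem:shearer} gives $\kappa\le12\theta$. Theorem \ref{thm:lifts} now applies with
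\begin{equation}\label{eq:t}
t\le(\sqrt{12}+13)\sqrt{r\theta},\qquad r\le676\,\theta+6,
\end{equation}
which suffices.

Now suppose that $P$ is large, of type $(a,l,s)$. Let $\Omega'$ be the transitive $G$-set obtained by replacing each block with the $as$ points of the small action; that is, induce the small action from the stabilizer of a block. For $\rho\in\mathcal L(\phi,\Delta)$, let $K'_\rho$ be the field corresponding to $\Omega'$. Apply Lemmas \ref{lem:large} and \ref{lem:swap}, with $F$ the subfield of $K_\rho$ given by the blocks. They show that $\rd(K'_\rho)\ll\Delta^{4/n}$. We will find a quotient $\Omega''$ of $\Omega'$ on which $\Gamma$ acts faithfully, with $|\Omega''|\le\log|\Gamma|$.

Let $M\le\Gamma$ be a minimal normal subgroup of $G$. On each block it induces a nontrivial normal subgroup of $P$ that is a product of isomorphic simple groups. This subgroup contains $A_a^s$, whose centralizer is trivial, so it equals $A_a^s$. Hence $M\simeq A_a^e$ for some $e$. Each $M$-orbit in $\Omega'$ has size $a$, and exactly one simple factor of $M$ acts nontrivially on it.

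Let $\Omega''$ be the set of stabilizers in $M$ of points of $\Omega'$, with $G$ acting by conjugation. As $a\ge7$, the group $A_a$ has exactly $a$ subgroups of index $a$. Therefore
\[
n'':=|\Omega''|\le ae\le e\log(a!/2)\le\log|\Gamma|.
\]
The $G$-map $\Omega'\to\Omega''$ is injective on each $M$-orbit, so $M$ acts faithfully on $\Omega''$. The kernel of $\Gamma$ on $\Omega''$ is thus a normal subgroup of $G$ meeting $M$ trivially, and so it centralizes $M$. It then acts trivially on every block, and is trivial.

It follows that $\rho$ is determined by $\phi$ and by its action $\rho''$ on $\Omega''$. The field $K_{\rho''}$ embeds in $K'_\rho$, so its discriminant is $O(\Delta^{4n''/n})$. This discriminant is composed of primes dividing $\Delta$, with bounded exponents, and so takes $O(\Delta^\epsilon)$ values. Apply Theorem \ref{thm:lifts} to the images of $G$ and $\Gamma$ in the symmetric group of $\Omega''$, with the homomorphism induced by $\phi$. Its parameters satisfy $\theta''=\log|\Gamma|/n''\ge1$ and $t''<r''\le682\,\theta''$. Since $n''\theta''/n=\theta$, the number of $\rho''$ is $\ll\Delta^{O(\theta)+\epsilon}$.
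\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
Fix an unrefinable chain of subgroups from $G$ down to a point stabilizer. For each $K\in\F_{n,k}(X;G)$ it gives a tower $k=F_0\subset F_1\subset\dots\subset F_h=K$ of primitive extensions. Let $\widetilde F_i$ be the normal closure of $F_i$ over $k$, and put $n_i=[F_i:k]$ and $g_i=[\widetilde F_i:\widetilde F_{i-1}]$. These numbers depend only on the chain, and
\[
\sum_{i=1}^hn_i\le2n,\qquad\prod_{i=1}^hg_i=|G|.
\]

Fix $\Delta=|\Disc(K)|$. We count the possibilities for $F_i$ given $F_{i-1}$. The integer $|\Disc(F_i)|$ divides $\Delta$, so it takes $O(\Delta^\epsilon)$ values, each at most $\Delta^{n_i/n}$. Number the embeddings of $F_{i-1}$, and then number the $dn_i$ embeddings of $F_i$ so that those above each embedding of $F_{i-1}$ form a prescribed block. The action of $G_\Q$ has one of $O_{n,d}(1)$ possible images in $S_{dn_i}$. Each satisfies the hypothesis of Proposition \ref{prop:step}, and the action $\phi$ on blocks is determined by $F_{i-1}$.

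The kernel $\Gamma$ is the Galois group of the normal closure of $F_i$ over that of $F_{i-1}$, both taken over $\Q$. The former is the compositum of $d$ conjugates of $\widetilde F_i$, so $|\Gamma|\le g_i^d$. The parameter in Proposition \ref{prop:step} is therefore at most $(\log g_i)/n_i$, and the number of $F_i$ is
\[
\ll_{n,d,\epsilon}\Delta^{O((\sqrt{n_i\log g_i}+\log g_i)/n)+\epsilon}.
\]
By the Cauchy--Schwarz inequality,
\[
\frac1n\sum_i\big(\sqrt{n_i\log g_i}+\log g_i\big)\le\sqrt{2\theta}+\theta.
\]
So there are $\ll\Delta^{O(\sqrt\theta+\theta)+\epsilon}$ fields $K$ with $|\Disc(K)|=\Delta$.

Finally, $\Delta/|\Disc(k)|^n$ is the norm of the relative discriminant, so each prime dividing it does so at least $\ind(G)$ times. There are $O_n(X^{1/\ind(G)})$ such integers up to $X$, and $1/\ind(G)\le3\theta$ by Lemma \ref{lem:shearer}. Taking $\epsilon=\theta$ completes the proof. \qed

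\begin{example}
Suppose that $G$ is primitive and not large, and that $\theta\le1/120$. The tower then has one step and $r=6$. By \eqref{eq:t}, we may take the exponent $41\sqrt\theta$. For the Monster group in its action of least degree, $\log|G|<125$ and $n>9.7\cdot10^{19}$. The exponent is then less than $5\cdot10^{-8}$, in place of the exponent $17/2$ of \cite[Theorem 1.5]{LO}.
\end{example}

\section{Bounds on number fields via varieties of general type}\label{sec:lang}

The following statement is the case of a one-dimensional base in \cite[Proposition 3.6]{BP}. It is deduced there from the uniform Bombieri--Lang theorem of \cite{UBL}, which is stated as \cite[Theorem 2.16]{BP}.

\begin{hypothesis}
Let $Y$ be a geometrically irreducible affine variety over $\Q$ of dimension at least $2$. Let $\psi\colon Y\to\mathbb A^1$ be a dominant morphism over $\Q$ whose geometric generic fiber is irreducible and of general type. Then there is a proper closed subset $E\subset Y$ such that $\#\{y\in Y(\Q)\setminus E:\psi(y)=c\}$ is bounded uniformly in $c\in\Z$.
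\end{hypothesis}

We apply this to many fields at once. A single power sum will cut out fibers that are only just of general type, and the resulting loss will be shared among all the fields.

\subsection{A quotient of a Fermat hypersurface}
Let $G\le S_n$ be transitive, and let $r\in\{1,2\}$ satisfy $r\ind(G)\ge2$. Let $h\ge n!$, put $N=nrh$, and let $G^h$ act on $V=((\mathbb A^n)^r)^h$, with the $j$th factor of $G^h$ acting diagonally on the $j$th copy of $(\mathbb A^n)^r$. The invariant
\[
f=x_1^{N+2}+\dots+x_N^{N+2}
\]
defines a morphism $\psi$ from $Y=V/G^h$ to $\mathbb A^1$.

\begin{lemma}\label{lem:fermat}
The geometric generic fiber of $\psi$ is irreducible and of general type.
\end{lemma}
\begin{proof}
After scaling, the fiber is a base change of a dense open subset of $Z/G^h$, where $Z\subset\mathbb P^N$ is the hypersurface $f=x_0^{N+2}$. This hypersurface is smooth and irreducible, with canonical bundle $\OO(1)$.

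If an element $g$ fixes $z\in Z$ and has eigenvalues $e^{2\pi ia_j}$ on $T_zZ$, with $0\le a_j<1$, its \emph{age} at $z$ is $\sum a_j$. Suppose that every $g\neq1$ has age at least $1$ at each of its fixed points. Then the action is free in codimension one, and $Z/G^h$ has canonical singularities by the Reid--Tai criterion \cite{Reid,Tai}. Its canonical class is ample, so it is of general type. It remains to check the ages.

A fixed point $z$ of $g$ is spanned by an eigenvector in $\mathbb A^{N+1}$, with eigenvalue $\lambda$, say. To obtain the eigenvalues on $T_zZ$, divide those on $\mathbb A^{N+1}$ by $\lambda$, then remove one copy of $1$ and one copy of the normal eigenvalue $\lambda^{-(N+2)}$.

If $\lambda=1$, the nontrivial eigenvalues are those of $g$ on $V$. A cycle of length $l$ contributes $(l-1)/2$ to the age, so the age is at least $r\ind(G)/2\ge1$.

If $\lambda\ne1$, then $\lambda$ occurs at most once for each nontrivial cycle of $g$ on the coordinates, so at most $N/2$ times. At least $N/2$ eigenvalues on $T_zZ$ are then nontrivial. Each is an $n!$th root of unity, so the age is at least $N/(2\cdot n!)\ge1$.
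\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
Keep the notation above, and let $M$ be the number of surjections $\rho\colon G_\Q\to G$ with $|\Disc(K_\rho)|\le X$. Let $E\subset Y$ be given by Hypothesis (U). Choose a nonzero polynomial $f_0$ on $V$ that vanishes on the preimage of $E$, and also wherever two coordinates are equal. Fix a prime $\ell>\deg f_0$. Put $T=C_0X^{1/n}$, where $C_0$ is large in terms of $n$ and $\ell$.

For each of the $M^h$ tuples $(\rho_1,\dots,\rho_h)$, Lemmas \ref{lem:coset} and \ref{lem:lattice} give $\gg T^NX^{-rh/2}$ points
\[
x\in\OO_{\rho_1}^r\times\dots\times\OO_{\rho_h}^r\qquad\text{with }\|x\|\le T\text{ and }f_0(x)\ne0.
\]
The coordinates of such an $x$ are distinct, so $x$ determines the tuple. Since $G_\Q$ acts on $x$ through $G^h$, its image in $Y$ is a rational point. This point lies outside $E$, and has at most $|G|^h$ preimages in $V$.

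Moreover, $f(x)$ is a sum of traces of algebraic integers, so it is an integer of size at most $NT^{N+2}$. By Hypothesis (U), each value is taken at a bounded number of our points. Therefore
\[
M^hT^NX^{-rh/2}\ll_{n,h}T^{N+2},\qquad\text{that is,}\qquad M\ll_{n,h}X^{\frac r2+\frac2{nh}}.
\]
Taking $h$ large gives $M\ll_{n,\epsilon}X^{r/2+\epsilon}$. We may always take $r=2$, and we may take $r=1$ if $G$ contains no transposition. Summing over $G$ proves the theorem for $k=\Q$.

For general $k$, regard the extensions as fields of degree $dn$ over $\Q$. The Galois group over $\Q$ of a $G$-extension of $k$ lies in $G\wr S_d$, which contains no transposition if $G$ contains none. So both bounds follow from the case $k=\Q$. \qed

\section{Proofs of theorems from the introduction}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:lie}: Groups of Lie type}
Let $S$ be the socle of $G$, and let $\Omega=G/H$ be the given action. We claim that $\mu_\Omega(g)\ge1/8$ for all $g\ne1$. Enlarge $H$ to a subgroup $H_1$ that is maximal subject to not containing $S$. It suffices to prove the claim for the quotient $G/H_1$. There the $S$-orbits are blocks, and the almost simple group $H_1S$ acts faithfully and primitively on the block $H_1S/H_1$. This primitive group can be large only if $S\simeq A_8$. By Lemma \ref{lem:large}, $g$ moves at least an eighth of the points of each block that it preserves. It moves every point of the other blocks, so the claim holds.

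By Lemma \ref{lem:swap} with $c=8$, each $K\in\F_{n,k}(X;G)$ corresponds to a $G$-extension of degree $n_0$ and discriminant $O(X^{16n_0/n})$. Suppose that $S$ is defined over $\mathbb F_q$. The order formulas give $\log|G|\ll m^2\log q$, and the Landazuri--Seitz bounds \cite{LandazuriSeitz} on the degrees of representations of $S$ give $\log n_0\gg m\log q$. Hence
\[
\log|G|\ll m\log n_0\ll(\log n_0)^2\ll n_0.
\]
Theorem \ref{thm:general} in degree $n_0$ now gives the exponent $O(\sqrt{n_0\log|G|}/n)$. The other forms of the bound follow since $n_0\le n$. \qed

\subsection{Proof of Theorem \ref{thm:primitive}: Primitive groups}
If $G$ is not large, then $\theta\ll(\log n)^2/n$ by Lemma \ref{lem:large}, and Theorem \ref{thm:general} suffices.

Suppose that $G$ is large, of type $(a,l,s)$. Since $G\ne A_n,S_n$, we have $s\ge2$ or $l\ge2$, and therefore $as\le2\sqrt n$. By Lemmas \ref{lem:large} and \ref{lem:swap}, each $K\in\F_{n,k}(X;G)$ corresponds to an extension of degree $as$ and discriminant $O(X^{4as/n})$. In degree $as$, the parameter $\theta$ is at most $\log(as)$. So Theorem \ref{thm:general} gives the exponent $O(\frac{as}n\log(as))=O(\log n/\sqrt n)$.

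For the lower bound, let $G=S_a$ act on the $n=\binom a2$ pairs, with $a\ge5$. For large $Y$ there are $\gg_a Y^{1/2}$ $S_a$-fields of degree $a$ and discriminant at most $Y$ \cite{EV,BSW}. The proportion of pairs moved by a permutation is at most twice the proportion of points that it moves. By Lemma \ref{lem:swap}, the corresponding fields of degree $n$ have discriminant $\ll Y^{4n/a}\le Y^{3\sqrt n}$. \qed

\subsection{Proof of Theorem \ref{thm:galois}: Galois extensions}
Put $R=X^{1/|G|}$. Let $\mathfrak f$ be the product of the finite primes of $k$ that ramify in the extension. Each divides the relative discriminant at least $|G|/2$ times, so $|\Disc(k)|^2N\mathfrak f\le R^2$. There are $O_d(R^3)$ choices for $\mathfrak f$, and we fix one.

Let $\mathcal G$ be the Galois group of the maximal extension of $k$ unramified at the finite primes not dividing $\mathfrak f$. A subextension of degree $n$ has discriminant $\ll(|\Disc(k)|N\mathfrak f)^n\le R^{2n}$. By Theorem \ref{thm:general}, if $P$ is transitive of degree $n$, then
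\begin{equation}\label{eq:surj}
\#\{\text{surjections }\mathcal G\to P\}\ll R^{O(\sqrt{n\log|P|}+\log|P|)}.
\end{equation}

Let $H$ be a finite group with a minimal normal subgroup $M$. We claim that a surjection $\mathcal G\to H/M$ has $\ll R^{O(|H|^{1/3}\sqrt{\log|H|})}$ surjective lifts to $H$. The theorem follows by applying this along a chief series of $G$, since the orders of the successive quotients $H$ at least double. Put $H_0=H/C_H(M)$.

Suppose that $M=S^e$ with $S$ nonabelian and simple. Then $H$ embeds in $H/M\times H_0$, so a lift is determined by a surjection onto $H_0$. The image of $M$ is the unique minimal normal subgroup of $H_0$. Hence $H_0$ acts faithfully on the conjugates of any proper nontrivial subgroup $U$ of one factor $S$. We can choose $U$ to have $O(|S|^{2/3})$ images under $\mathrm{Aut}(S)$. If $S$ is of Lie type, take a Sylow subgroup in the defining characteristic, which has order at least $|S|^{1/3}$. If $S$ is alternating, take a point stabilizer. Only finitely many other $S$ remain. The action then has degree $\ll e|S|^{2/3}\ll|H|^{2/3}$, and \eqref{eq:surj} proves the claim.

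Now suppose that $M$ is abelian, so that it is an irreducible $\mathbb F_p[H_0]$-module and $|M||H_0|\le|H|$. The number of lifts is at most the number of cocycles $\mathcal G\to M$. Let $L/k$ be the $H_0$-extension determined by the given surjection. Restriction to the subgroup of $\mathcal G$ fixing $L$ sends cocycles to equivariant homomorphisms into $M$, with fibers of bounded size. A nonzero equivariant homomorphism is onto.

If $|M|\le|H|^{2/3}$, note that the cocycles with nonzero restriction give distinct surjections onto $M\rtimes H_0$. This group acts faithfully and transitively on $M$, so \eqref{eq:surj} proves the claim. Otherwise $|H_0|\le|H|^{1/3}$. By irreducibility, an equivariant homomorphism is determined by its composite with a fixed nonzero linear form $M\to\mathbb F_p$. By class field theory and the trivial bound on the class number, the number of such composites is $\ll|\Disc(L)|\,N\mathfrak f\ll R^{2|H_0|+2}$. This proves the claim. \qed

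\subsection{Proof of Corollary \ref{cor:factors}: Restricted composition factors}
Mar\'oti \cite[Corollary 1.5]{Maroti} shows that such a group has order at most $a!^{(n-1)/(a-1)}$. Since $a!\le a^{a-1}$, we have $\theta\le\log a$, and Theorem \ref{thm:general} applies. \qed

\begin{thebibliography}{BST+20}

\bibitem[A+26]{UBL} L. Alp\"oge et al., \emph{Uniform Bombieri--Lang}, Lean formalization, 2026, as quoted in \cite{BP}.

\bibitem[Ben26]{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.

\bibitem[Bha25]{Bhargava} M. Bhargava, \emph{Galois groups of random integer polynomials and van der Waerden's conjecture}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem[BST+20]{BSTTTZ} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, and Y. Zhao, \emph{Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. \textbf{33} (2020).

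\bibitem[BSW22]{BSW} M. Bhargava, A. Shankar, and X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. \textbf{228} (2022).

\bibitem[BP89]{BombieriPila} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989).

\bibitem[CD23]{CD} S. Chow and R. Dietmann, \emph{Enumerative Galois theory for number fields}, arXiv:2304.11991.

\bibitem[CGFS86]{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl, and J. B. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A \textbf{43} (1986).

\bibitem[Cou20]{Couveignes} J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. (2) \textbf{192} (2020).

\bibitem[EV06]{EV} J. S. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. (2) \textbf{163} (2006).

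\bibitem[HB02]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002).

\bibitem[LS74]{LandazuriSeitz} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974).

\bibitem[LO23]{LO} R. J. Lemke Oliver, \emph{Uniform exponent bounds on the number of primitive extensions of number fields}, arXiv:2311.06947.

\bibitem[LO24]{LO-Galois} R. J. Lemke Oliver, \emph{Enumerating Galois extensions of number fields}, arXiv:2406.04033.

\bibitem[LOT22]{LOT} R. J. Lemke Oliver and F. Thorne, \emph{Upper bounds on number fields of given degree and bounded discriminant}, Duke Math. J. \textbf{171} (2022).

\bibitem[LS91]{LS} M. W. Liebeck and J. Saxl, \emph{Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces}, Proc. London Math. Soc. (3) \textbf{63} (1991).

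\bibitem[Mal02]{Malle} G. Malle, \emph{On the distribution of Galois groups}, J. Number Theory \textbf{92} (2002).

\bibitem[Mar02]{Maroti} A. Mar\'oti, \emph{On the orders of primitive groups}, J. Algebra \textbf{258} (2002).

\bibitem[Rei87]{Reid} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. \textbf{46} (1987).

\bibitem[Sch95]{Schmidt} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque \textbf{228} (1995).

\bibitem[Tai82]{Tai} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982).

\bibitem[Yas14]{Yasuda} T. Yasuda, \emph{Densities of rational points and number fields}, preprint, 2014.

\end{thebibliography}

\end{document}
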